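\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}\newcommand{\fu}{\mathfrak u}
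\newcommand{\eps}{\varepsilon}\newcommand{\bsl}{\backslash}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Mass equidistribution for cohomological Hecke eigenforms]{Mass equidistribution for cohomological Hecke eigenforms of large weight on compact arithmetic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact congruence locally symmetric space attached to a $\Q$-simple group. We prove that the mass of harmonic Hecke eigenforms on $M$ with coefficients in a local system becomes equidistributed as the weight grows, for every cohomological type other than the discrete series. If the group has no discrete series, this covers all harmonic Hecke eigenforms whose weights recede from the walls. For complex simple groups and for $\mathrm{SL}(n,\R)$ with $n$ odd, the weights may tend to infinity in any manner. These are analogues of the Holowinsky--Soundararajan theorem in arbitrarily large dimension and rank. The proof rests on an amplifier that works against every proper reductive subgroup.
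\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a Riemannian manifold of finite volume, and $\{\omega_j\}$ a sequence of $L^2$-normalized sections of Hermitian vector bundles over $M$. One says that the mass of the $\omega_j$ \emph{equidistributes} if
\begin{equation}\label{eq:que}
\int_M f\,|\omega_j|^2\longrightarrow \frac1{\vol M}\int_M f,\qquad f\in C_c(M).
\end{equation}
Rudnick and Sarnak \cite{RS} conjectured \eqref{eq:que} for Laplace eigenfunctions on closed negatively curved manifolds. For Hecke--Maass forms on compact congruence surfaces, Lindenstrauss \cite{Lin} proved it by ergodic methods. His approach was extended to division algebras of prime degree by Silberman and Venkatesh \cite{SV1,SV2}, and to products of hyperbolic $2$- and $3$-spaces by Shem-Tov and Silberman \cite{SS1}.

In the \emph{weight aspect} it is the bundle that varies. Holowinsky and Soundararajan \cite{HS} proved \eqref{eq:que} for holomorphic Hecke cusp forms of growing weight on the modular surface, and Nelson \cite{Ne12} did so for Hilbert modular forms. On a general locally symmetric space, the role of holomorphic forms is taken by harmonic forms with coefficients in a local system. Marshall \cite{Ma11} proved \eqref{eq:que} for such forms on $\mathrm{GL}(2)$ over number fields, assuming the Ramanujan conjecture; for Bianchi modular forms the latter is a theorem \cite{BCGNT}. These proofs combine Fourier expansions at a cusp with the triple product formula. For compact Shimura curves and for Saito--Kurokawa lifts there are conditional results \cite{Ne22,JLS}, but neither tool is at hand for a compact quotient of a general semisimple group. Ergodic methods have not been used in this aspect, since no microlocal lift is known for holomorphic forms, see the introductions of \cite{Ma11,FS}.

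We shall see that this obstacle is particular to the discrete series. Let $\bG$ be an adjoint, $\Q$-simple, $\Q$-anisotropic group, $G:=\bG(\R)^0$, and $K\subset G$ a maximal compact subgroup. Let $M=\bG(\Q)\bsl\bG(\A)/KK_f$ be an associated compact locally symmetric space, which in this introduction we take to be connected. Consider normalized harmonic Hecke eigenforms $\omega_j$ on $M$ with coefficients in irreducible finite-dimensional representations $V_j$ of $G$.

Our first main result, Theorem \ref{thm:main1}, concerns forms of a given type. By Vogan and Zuckerman \cite{VZ}, harmonic forms belong at each simple factor $G_1$ of $G$ to representations $A_\fq(\lambda)$, where $\fq=\fl\oplus\fu$ is a $\theta$-stable parabolic subalgebra. We prove \eqref{eq:que} whenever the $\omega_j$ belong at one factor to representations $A_\fq(\lambda_j)$ outside the discrete series, and
\begin{equation}\label{eq:growth}
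\ip{\lambda_j,\gamma}\longrightarrow\infty\qquad\text{for all weights $\gamma$ of $\fu\cap\fp_\C$}.
\end{equation}
For example, on a closed congruence hyperbolic $n$-manifold this applies to harmonic $q$-forms with $0<q<n/2$, as soon as the $q$-th entry of the highest weight tends to infinity.

Our second main result, Theorem \ref{thm:main2}, makes no assumption on the type. If some factor $G_1$ has no discrete series, then \eqref{eq:que} holds for all sequences $\omega_j$ whose highest weights $\lambda_j$ at $G_1$ satisfy
\begin{equation}\label{eq:walls}
\min_{\alpha>0}\ip{\lambda_j,\alpha}\longrightarrow\infty .
\end{equation}
This includes the groups $\mathrm{SL}(n,\R)$ for $n\ge3$, $\mathrm{SL}(n,\mathbb H)$ for $n\geq2$, $\mathrm{SO}(p,q)$ for $pq>1$ odd, and all complex groups. If $G_1$ is complex or equals $\mathrm{SL}(n,\R)$ with $n$ odd, it suffices that $|\lambda_j|\to\infty$. The Ramanujan conjecture is not assumed anywhere.

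The proof has three parts. First, a Casimir computation shows that limit measures of lowest $K$-type vectors are invariant under a split one-parameter subgroup. This is in the spirit of the lifts in \cite{SV1,BO,NV}. The subgroup is in general singular, and its centralizer large.

Second, we bound the mass near proper subvarieties by arithmetic amplification \cite{IS,BL,SV2}, using the induction on dimension of \cite{SS1,SS2}. The amplifiers of \cite{Ma14,SS2} require the stabilizer $\bH$ of the subvariety to be small. De Faveri and Shem-Tov \cite{FS} recently passed this barrier for certain lifts to $\mathrm{SO}(4,1)$, by means of Hecke operators whose restriction to $\bH$ is exceptionally small. In Proposition \ref{prop:amp} we construct an amplifier for every proper reductive $\bH$. It is adapted to a representation of $\bH$ as well as to one of $\bG$; cancellation coming from the spectrum of a subgroup is also used in \cite{Ne23}.

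Third, we observe that these bounds survive conditioning on Hecke-invariant sets. Since leafwise measures are Hecke-invariant, as in \cite{Lin}, the entropy relative to them is positive. This yields unipotent invariance without the low entropy method of \cite{Lin,EL08}, and Ratner's theorem finishes the proof.

The argument gives no rate of convergence and does not treat non-compact quotients. It also says nothing about forms that lie in the discrete series at every factor, such as holomorphic forms of large weight.

Section \ref{sec:2} introduces the class of limit measures. The amplifier is constructed in Section \ref{sec:3} and applied in Section \ref{sec:4}. Section \ref{sec:5} contains the rigidity theorem, and Section \ref{sec:6} the main results.

\section{Hecke operators and limit measures}\label{sec:2}

Let $\bG\subset \mathrm{SL}(N)$ be a connected adjoint group over $\Q$ which is $\Q$-simple and $\Q$-anisotropic. Assume that $G:=\bG(\R)^0$ is non-compact, and write $\fg$ for its Lie algebra. For an open compact subgroup $K_f\subset\bG(\A_f)$ put
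\[
S:=\bG(\A)/K_f,\qquad X:=\bG(\Q)\bsl S .
\]
Then $X$ is a finite union of compact quotients $\Gamma_i\bsl G$. Subsets of $S$ are regarded as right $K_f$-invariant subsets of $\bG(\A)$. The lift of a measure $\mu$ on $X$ to $S$, or to an intermediate covering, is denoted by $\tilde\mu$.

Fix a number field $E$, possibly $\Q$. Let $\cP$ consist of all but finitely many of the primes that split completely in $E$, chosen so that $K_p:=\bG(\Z_p)$ is hyperspecial and a direct factor of $K_f$ for $p\in\cP$. Let $\cH_p$ be the spherical Hecke algebra of $(\bG(\Q_p),K_p)$, and $\cH:=\bigotimes_{p\in\cP}\cH_p$. It acts on $L^2(X)$ by $(T\phi)(x)=\int T(g)\phi(xg)\,dg$ and commutes with $G$. A \emph{Hecke eigenfunction} is an eigenfunction of $\cH$. Two points of $X$ are \emph{Hecke equivalent} if they have representatives that differ on the right by an element of $\prod'_{p\in\cP}\bG(\Q_p)$. A union of equivalence classes is called \emph{Hecke-invariant}.

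\begin{definition}
Let $\cM$ be the set of weak limits of measures $|\phi_j|^2dx$, where the $\phi_j\in L^2(X)$ are unit vectors such that, for some character $\chi$ of $\cH$,
\[
\|T\phi_j-\chi(T)\phi_j\|\longrightarrow0,\qquad T\in\cH .
\]
\end{definition}

Necessarily $|\chi(T)|\le\|T\|_{L^1}$. The set $\cM$ is stable under translation by $G$. Since $\cH$ has countable dimension, a diagonal argument shows that $\cM$ is weakly closed. In particular, it contains all limit measures of Hecke eigenfunctions, whatever their eigenvalues.

\begin{lem}\label{lem:restrict}
If $\mu\in\cM$ and $B$ is a Hecke-invariant Borel set with $\mu(B)>0$, then $\mu(B)^{-1}\mu|_B\in\cM$.
\end{lem}

\begin{proof}
Let $T$ run through the characteristic functions of double cosets, viewed as correspondences on $X$. For continuous $b$, Cauchy--Schwarz gives
\[
\limsup_j\|[T,b]\phi_j\|^2\le\|T\|_{L^1}\int_X\sum_{x\in T^*(y)}|b(x)-b(y)|^2\,d\mu(y).
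\]
Choose continuous $b_k:X\to[0,1]$ converging to $1_B$ almost everywhere for each of the countably many measures $f\mapsto\mu(T^*f)$. For $b=b_k$ the right-hand side tends to $0$, because $B$ is Hecke-invariant. If $j_k$ grows fast enough, the normalized functions $b_k\phi_{j_k}$ therefore have the required properties.
\end{proof}

\section{An amplifier for arbitrary reductive subgroups}\label{sec:3}

\subsection{Restriction of Hecke operators}
Let $E_0$ be a number field that splits $\bG$, and $\bH\subsetneq\bG$ a connected reductive subgroup, defined and split over $E_0$. Choose split maximal tori $\mathbf T_H\subset\mathbf T$ of $\bH$ and $\bG$. Let $X_*$ be the cocharacter lattice of $\mathbf T$, and give $\fa:=X_*\otimes\R$ an inner product invariant under the Weyl group $W$. Let $\fa_H\subset\fa$ be the subspace belonging to $\mathbf T_H$. Fix a closed chamber $\fa_H^+$ of $\bH$, with simple roots $\Delta_H$ and longest Weyl element $w_0$. Every element of the Weyl group of $\bH$ is the restriction of an element of $W$. Put $r(\kappa):=\frac14\sum_\alpha|\alpha(\kappa)|$, summed over all roots of $\bG$, and define $r_H$ on $\fa_H$ likewise. Then $d:=r-r_H$ is the corresponding sum over the weights of $\Lie\bG/\Lie\bH$, so it is convex and even.

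Let $p$ be large, and fix an embedding $E_0\to\Q_p$. Then $K_p$ and $K_H:=K_p\cap H_p$ are hyperspecial subgroups of $\bG(\Q_p)$ and $H_p:=\bH(\Q_p)$, adapted to the chosen tori. For $\kappa\in X_*$ put $T_\kappa:=p^{-r(\kappa)}1_{K_p\kappa(p)K_p}$, and define $T^H_\tau$ similarly. The Cartan decompositions give
\begin{equation}\label{eq:res}
T_\kappa|_{H_p}=\sum_{\tau\in W\kappa\cap\fa_H^+}p^{-d(\tau)}\,T^H_\tau .
\end{equation}
For dominant $\kappa$, let $\ch_\kappa$ be the irreducible character of the dual group with highest weight $\kappa$. By Macdonald's formula, see \cite{Gross}, the Satake transform of $T_\kappa$ is
\begin{equation}\label{eq:satake}
\widehat T_\kappa=\ch_\kappa+\sum_{\kappa'<\kappa}O_\kappa(p^{-1})\ch_{\kappa'} ,
\end{equation}
and the same holds for $\bH$. If $\sigma$ is an irreducible unitary spherical representation of $H_p$ and $T\in\cH_p$, we write $\ell_\sigma(T)$ for the eigenvalue of $T|_{H_p}$ on $\sigma^{K_H}$, where $\vol K_H=1$.

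We need the following constraint on $\sigma$. The inequality in it is the known fundamental parallelepiped bound, see \cite{BC,JLLM}. We recall the usual deformation argument.

\begin{lem}\label{lem:fpp}
Let $s$ be the Satake parameter of $\sigma$, chosen such that $|s^\tau|=p^{\ip{\nu_H,\tau}}$ with $\nu_H\in\fa_H^+$. Then $\nu_H$ is orthogonal to the central cocharacters of $\bH$, one has $-w_0\nu_H=\nu_H$, and $\ip{\nu_H,\beta^\vee}\le1$ for all $\beta\in\Delta_H$.
\end{lem}

\begin{proof}
The central character of $\sigma$ is unitary, and $ws=\bar s^{-1}$ for some Weyl element $w$. This gives the first two assertions.

Suppose that $\ip{\nu_H,\beta^\vee}>1$. Let $\varpi$ be the sum of the fundamental weights of $\beta$ and $-w_0\beta$, and $L$ the Levi subgroup defined by the other simple roots. For $x\ge0$, let $\sigma_x$ be the irreducible spherical representation with parameter $s_x:=sp^{x\varpi}$. It is the image of the normalized long intertwining operator on the principal series \cite{Cas,Kato}. The rank one factors of this operator at positive roots $\gamma$ outside $L$ are isomorphisms, since $|s_x^{\gamma^\vee}|>p$. Hence $\sigma_x$ is parabolically induced from an unramified twist of a fixed representation of $L$. In particular, $\dim\sigma_x^{K'}$ is independent of $x$ for each open subgroup $K'\subset K_H$.

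Since $w_0w$ fixes $\nu_H$, it fixes $\varpi$, and so $ws_x=\bar s_x^{-1}$. The spherical functions of the $\sigma_x$ thus define a continuous family of Hermitian forms on $C_c(K'\bsl H_p/K_H)$ of constant finite rank $\dim\sigma_x^{K'}$. Their signature is constant, so every $\sigma_x$ is unitary. This is impossible, since the parameters of unitary representations are bounded.
\end{proof}

\subsection{Construction of the amplifier}

\begin{proposition}\label{prop:amp}
For every $\eta>0$ there exists $R=R(\eta,\bG,\bH)$ with the following property. Let $p\ge R$, let $\chi$ be a character of $\cH_p$ bounded by the $L^1$-norm, and $\sigma$ an irreducible unitary spherical representation of $H_p$. Then some linear combination $T$ of the $T_\kappa$ with $|\kappa|\le R$ satisfies
\[
\chi(T)=1,\qquad \ell_\sigma(T)=0,\qquad \ell_\sigma(T^*T)\le p^\eta .
\]
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $(p,\chi,\sigma)$ for $R=1,2,\dots$; we suppress the index. No multiple of $T_\kappa-\ell_\sigma(T_\kappa)$ is then a solution. Hence, for each fixed $\kappa$ and all large $R$,
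\begin{equation}\label{eq:fail}
|\chi(T_\kappa)-\ell_\sigma(T_\kappa)|^2\le p^{-\eta}\,|\ell_\sigma(T_\kappa^*T_\kappa)| .
\end{equation}

Fix a non-principal ultrafilter. For a sequence $z$ of complex numbers let $\deg z$ be the limit of $\log_p|z|$ along it. The sequences of degree $\le0$ modulo those of degree $<0$ form a field, and we write $[z]$ for the class of $z$.

Let $t$ be the Satake parameter of $\chi$. Each $t^\kappa$ is a root of a monic polynomial with $W$-invariant coefficients, so it has finite degree. Define $\nu\in\fa$ by $\ip{\nu,\kappa}=\deg t^\kappa$, and put $\mathbf t^\kappa:=[p^{-\ip{\nu,\kappa}}t^\kappa]$. For a set $I$ of simple roots, let $\ch^I_\kappa$ be given by Weyl's character formula for the corresponding Levi subgroup of the dual group. It is a Laurent polynomial for every $\kappa\in X_*$. Take any chamber whose closure contains $\nu$, and let $I$ be the set of its simple roots with $\ip{\nu,\alpha^\vee}=0$. Keeping the monomials of top degree in \eqref{eq:satake}, we get
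\begin{equation}\label{eq:top}
\deg\chi(T_\kappa)\le\ip{\nu,\kappa},\qquad \big[p^{-\ip{\nu,\kappa}}\chi(T_\kappa)\big]=\ch^I_\kappa(\mathbf t)
\end{equation}
for dominant $\kappa$. In the same way $\sigma$ gives rise to $\nu_H\in\fa_H^+$, $\mathbf s$ and $J\subset\Delta_H$. The analogue of \eqref{eq:top} holds, and $\nu_H$ has the properties listed in Lemma \ref{lem:fpp}.

By Weyl's formula, $m\mapsto\ch^I_{\kappa+m\kappa'}(\mathbf t)$ satisfies a linear recurrence whose characteristic roots are non-zero. Such a sequence cannot vanish for all large $m$ without vanishing identically. As $\ch_0^I=1$, this has two consequences.
\begin{enumerate}
\item[(a)] For each $\kappa$ there is $m\ge1$ with $\ch^I_{m\kappa}(\mathbf t)\ne0$, and likewise for $\ch^J(\mathbf s)$.
\item[(b)] A linear combination of such functions of $\kappa$ that vanishes on the lattice points of a non-empty open cone vanishes on all of $X_*$.
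\end{enumerate}

\emph{Step 1: the size of $\ell_\sigma$.} The function $\psi(\tau):=\ip{\nu_H,\tau}-d(\tau)$ is concave and positively homogeneous on $\fa_H^+$. Let $\zeta$ be the unique point of $\fa_H^+$ at which $\psi(\tau)-|\tau|^2/2$ is maximal. Varying $\zeta$ by scalars, and using $\psi(\zeta+x\tau)\ge\psi(\zeta)+x\psi(\tau)$ for small $x>0$, we find
\[
\psi(\zeta)=|\zeta|^2,\qquad \psi(\tau)\le\ip{\zeta,\tau}\le h(\tau)\quad(\tau\in\fa_H^+),\qquad\text{where } h(\kappa):=\max_{w\in W}\ip{w\zeta,\kappa}.
\]
By \eqref{eq:res}, $\deg\ell_\sigma(T_\kappa)\le h(\kappa)$. Uniqueness gives $-w_0\zeta=\zeta$, so $h$ is even. By \eqref{eq:satake}, $T_\kappa^*T_\kappa$ is a combination with bounded coefficients of operators $T_{\kappa'}$ with $\kappa'$ in the convex hull of $W\kappa-W\kappa$. Hence $\deg\ell_\sigma(T_\kappa^*T_\kappa)\le2h(\kappa)$. Now \eqref{eq:fail} and \eqref{eq:res} imply, for all $\kappa\in X_*$,
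\begin{equation}\label{eq:compare}
\deg\chi(T_\kappa)\le h(\kappa),\qquad \big[p^{-h(\kappa)}\chi(T_\kappa)\big]=\sum_{\tau\in W\kappa\cap\mathcal C}\ch^J_\tau(\mathbf s),
\end{equation}
where $\mathcal C:=\{\tau\in\fa_H^+\mid\psi(\tau)=h(\tau)\}$. This is a closed convex cone, on which $\psi=\ip{\zeta,\cdot}=h$.

\emph{Step 2: $\nu=\zeta$.} Choose a chamber of $\bG$ whose closure contains $\zeta$, and conjugate $t$ so that $\nu$ is dominant too. By (a), \eqref{eq:top} and \eqref{eq:compare}, we have $\ip{\nu,\cdot}\le\ip{\zeta,\cdot}$ on the dominant cone. In particular $|\nu|^2\le\ip{\zeta,\nu}$.

Let $\mathcal F$ be the set of $\tau\in\fa_H$ at which every root of $\bG$ has the same sign ($+$, $0$ or $-$) as at $\zeta$. It is a rational cone in $\fa_H^+$, open in its span. On $\mathcal F$ the function $\psi-h$ is linear and non-positive, and it vanishes at $\zeta$. So $\mathcal F\subset\mathcal C$. A lattice point $\tau\in\mathcal F$ is dominant with the same stabilizer as $\zeta$, so it is the only maximum of $\ip{\zeta,\cdot}$ on $W\tau$. For $\kappa=m\tau$, the sum in \eqref{eq:compare} therefore reduces to $\ch^J_{m\tau}(\mathbf s)$, which is non-zero for some $m\ge1$. By \eqref{eq:top} this forces $\ip{\nu,\tau}=\ip{\zeta,\tau}$. By linearity $\ip{\nu,\zeta}=|\zeta|^2$, and hence $|\nu-\zeta|^2\le0$.

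\emph{Step 3: $\mathcal C$ is a chamber.} If $\mathcal C$ had no interior points in $\fa$, the right-hand side of the identity in \eqref{eq:compare} would vanish on an open subcone of the dominant chamber. By \eqref{eq:top} and (b), $\ch^I_\kappa(\mathbf t)$ would vanish identically, which is false at $\kappa=0$. So $\fa_H=\fa$, and $\mathcal C$ meets an open chamber $\mathcal D$ of $\bG$. Since $\psi-h$ is linear on $\mathcal D$, we get $\mathcal D\subset\mathcal C$. Since $h=\ip{\zeta,\cdot}$ there, $\zeta$ lies in the closure of $\mathcal D$, and we take $\mathcal D$ as the dominant chamber. Let $\rho$ and $\rho_H$ be the half-sums of positive roots. The identity $\psi=\ip{\zeta,\cdot}$ on $\mathcal D$ reads
\begin{equation}\label{eq:rho}
\ip{\nu_H,\cdot}+\rho_H=\ip{\zeta,\cdot}+\rho .
\end{equation}
This determines $\rho$, so $\mathcal C$ meets no other open chamber. Applying \eqref{eq:top} and \eqref{eq:compare} to $\kappa\in\mathcal D$, and then (b), we obtain
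\begin{equation}\label{eq:chars}
\ch^I_\kappa(\mathbf t)=\ch^J_\kappa(\mathbf s)\qquad\text{for all }\kappa\in X_* .
\end{equation}

\emph{Step 4: the contradiction.} Let $\Delta$ be the set of simple roots of $\bG$, and $\varpi_\alpha^\vee$ the fundamental coweights. They lie in $X_*$ because $\bG$ is adjoint. For $\beta\in\Delta_H$, \eqref{eq:rho} and Lemma \ref{lem:fpp} give
\begin{equation}\label{eq:height}
\ip{\zeta,\beta^\vee}+\rho(\beta^\vee)=1+\ip{\nu_H,\beta^\vee}\le2,
\end{equation}
where $\rho(\beta^\vee)$ is the height of $\beta^\vee$ as a coroot of $\bG$. Taking $\beta\in J$ shows $J\subset I$.

If $\Delta_H\subset\Delta$, choose $\alpha\in\Delta\setminus\Delta_H$, which is possible as $\bH\ne\bG$. Then $\varpi_\alpha^\vee$ is central in $\bH$. The left-hand side of \eqref{eq:rho} vanishes on it, while the right-hand side is positive. So there must be some $\beta\in\Delta_H\setminus\Delta$. By \eqref{eq:height}, $\beta^\vee=\alpha_1^\vee+\alpha_2^\vee$ with $\alpha_1,\alpha_2\in I$. As $\beta$ is simple for $\bH$, these do not both lie in $J$. Pick $\alpha\in I\setminus J$ and put $\kappa:=-\varpi_\alpha^\vee$. Since $\alpha(\kappa)=-1$, Weyl's formula gives $\ch^I_\kappa=0$. Since the roots in $J$ vanish on $\kappa$, we have $\ch^J_\kappa(\mathbf s)=\mathbf s^\kappa\ne0$. This contradicts \eqref{eq:chars}.
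\end{proof}

\section{Non-concentration near algebraic subvarieties}\label{sec:4}

We argue with sequences, which spares us effective algebraic geometry. Fix $\mu_n\in\cM$, positive numbers $\eps_n\to0$, and a non-principal ultrafilter. Limits and the words \emph{almost all} refer to this ultrafilter. A sequence $A_n>0$ is \emph{subpolynomial} if $\log A_n/\log\eps_n\to0$. Let ${}^*\Q$ be the ultrapower of $\Q$, and $\F\subset{}^*\Q$ the subfield of sequences of subpolynomial height. The height of a root of a polynomial is polynomially bounded in the heights of the coefficients, so $\F$ is algebraically closed in ${}^*\Q$. A polynomial $f$ or a linear subspace $\mathcal V$ over $\F$ has components $f_n$, $\mathcal V_n$ over $\Q$ for almost all $n$.

As $\bG$ is anisotropic, each connected $\Q$-subgroup $\bH$ is reductive, has no non-trivial $\Q$-character, and $\bH(\Q)\bsl\bH(\A)$ is compact. Put $G_p(R):=\{g\in\bG(\Q_p)\mid\|g^{\pm1}\|_p\le p^R\}$.

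\subsection{Amplification}
The primes will be supplied by Chebyshev's argument.

\begin{lem}\label{lem:primes}
For each $e\ge1$ there is $c>0$ with the following property. If $L$ is large and $f\in\Z[x]$ is monic of degree $e$ with coefficients bounded by $\sqrt L$, then $f$ has a root modulo at least $L^c$ primes $p\le L^{e+1}$.
\end{lem}

\begin{proof}
For integers $L/2<m\le L$ we have $L/4\le f(m)\le L^{e+1}$. Let $b$ be the number of primes dividing the product of these values. If $\vartheta\in\overline\Q_p$ is a root of $f$ and $k\ge0$ an integer, the $m$ with $v_p(m-\vartheta)>k$ lie in one class modulo $p^{k+1}$. Hence $\sum_mv_p(f(m))\log p\ll_e L\log p/(p-1)+\log L$ for each of the $b$ primes. Summation gives $L\log L\ll_eL\log(2b)+b\log L$.
\end{proof}

\begin{proposition}\label{prop:spread}
Let $\bH\subsetneq\bG$ be a connected $\F$-subgroup, and $\bH_n$ connected $\Q$-subgroups with Lie algebras $(\Lie\bH)_n$. Let $B_n$ be open subsets of a fixed compact set $\Omega\subset S$ such that $\tilde\mu_n(B_n)$ is subpolynomial. Then there are $R$ and a subpolynomial sequence $P_n$ such that
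\[
\tilde\mu_n\big(\bH_n(\Q)\bsl\Sigma_n\big)\longrightarrow\infty,\qquad \Sigma_n:=\bigcup_{p\in\cP,\ p\le P_n}\bH_n(\A)\,\overline{B_n}\,G_p(R).
\]
\end{proposition}

\begin{proof}
\emph{Choice of primes.} The group $\bH$ is reductive, since $\bG(\F)$ has no non-trivial unipotent elements. Semisimple subalgebras are rigid \cite{Ri}, and so are subtori of their centralizers. Hence $\bH=g\bH_0g^{-1}$ with $g\in\bG(\overline\F)$ and $\bH_0$ defined over $\overline\Q$. Let $E_0\supset E$ be a Galois number field over which $\bG$ and $\bH_0$ are defined and split. Let $\F(\vartheta)$ be a finite extension containing $E_0$ and the entries of $g$. After scaling $\vartheta$, its minimal polynomial has monic components $f_n\in\Z[x]$, of some fixed degree $e$.

Write a generator of $E_0$ and the entries of $g$ as polynomials in $\vartheta$. The relations they satisfy are finitely many polynomial congruences, which hold modulo $f_n$ for almost all $n$. Let $D_n$ be the absolute value of the product of the denominators occurring here, the discriminant of $f_n$, and a sufficiently divisible fixed integer. Then $D_n$ is subpolynomial. If $p\nmid D_n$ and $f_n$ has a root modulo $p$, then $f_n$ has a root in $\Z_p$. This root yields an embedding $E_0\to\Q_p$ and an element of $K_p$ conjugating $\bH_0$ to $\bH_n$. Thus $p\in\cP$, and Proposition \ref{prop:amp} for $\bH_0$ applies to $H_p:=\bH_n(\Q_p)$. We may also assume that the $p$-component of $\Omega$ is $K_p$.

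Let $A_n\geq 2$ be a subpolynomial upper bound for $D_n$, the height of $f_n$, and $\tilde\mu_n(B_n)^{-1}$. Define $L_n$ by $(\log L_n)^2=\log A_n\,|\log\eps_n|$. Then $P_n:=L_n^{e+1}$ is subpolynomial, and $A_n=L_n^{o(1)}$. By Lemma \ref{lem:primes} there are at least $L_n^c/2$ primes $p\le P_n$ of the kind just described. Put $\eta:=c/(2e+2)$, and choose $R$ so that $G_p(R)$ supports the operators given by Proposition \ref{prop:amp}.

\emph{The contribution of one prime.} Fix $n$ and such a prime $p$. Put
\begin{align*}
Z&:=\bH_n(\Q)\bsl\bH_n(\A)B_n,\\
Z_p&:=\bH_n(\Q)\bsl\{x\in\bH_n(\A)\overline{B_n}G_p(R)\mid x_p\notin H_pK_p\}.
\end{align*}
The set $Z$ is open and relatively compact, and $Z_p$ is compact. We claim that
\begin{equation}\label{eq:leak}
\tilde\mu_n(Z)\le 8p^\eta\,\tilde\mu_n(Z_p).
\end{equation}
The set $\bH_n(\A)B_n$ is the product of a set $S'$ away from $p$ with $H_p/K_H$. So $L^2(Z)$ is the space of $K_H$-invariants in the unitary representation $L^2(\bH_n(\Q)\bsl(S'\times H_p))$ of $H_p$. The compression of $T\in\cH_p$ from $L^2(\bH_n(\Q)\bsl S)$ to $L^2(Z)$ is the action of $T|_{H_p}$. By the spectral theorem, $L^2(Z)$ decomposes over the compact set of unitary spherical $\sigma$, and this compression becomes multiplication by $\ell_\sigma(T)$.

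Let $\phi_j$ and $\chi$ define $\mu_n$. By Proposition \ref{prop:amp} and continuity, there are a finite Borel partition of the set of $\sigma$ and operators $T_i$ such that, on the $i$-th piece,
\[
\chi(T_i)=1,\qquad|\ell_\sigma(T_i)|\le1/2,\qquad \ell_\sigma(T_i^*T_i)\le2p^\eta .
\]
Lift $\phi_j$ to $\bH_n(\Q)\bsl S$ and decompose $\Phi:=1_Z\phi_j=\sum_i\Phi_i$ according to this partition. The function $\Psi:=\sum_iT_i^*\Phi_i$ vanishes outside $Z\cup Z_p$. As $j\to\infty$ it satisfies
\[
\ip{\phi_j,\Psi}=\|\Phi\|^2+o(1),\qquad|\ip{\Phi,\Psi}|\le\|\Phi\|^2/2,\qquad\|\Psi\|^2\le2p^\eta\|\Phi\|^2 .
\]
In the last bound the cross terms vanish, because the compression of $T_kT_i^*$ preserves the spectral subspaces. Consequently
\[
\|\Phi\|^2/2\le(2p^\eta)^{1/2}\,\|\Phi\|\,\|\phi_j\|_{L^2(Z_p)}+o(1),
\]
and \eqref{eq:leak} follows in the limit.

Finally, the sets $Z_p$ are pairwise disjoint. Also $\tilde\mu_n(Z)\gg\tilde\mu_n(B_n)$, since $\Omega\to X$ has bounded fibres. Summing \eqref{eq:leak} over $p$ gives $\tilde\mu_n(\bH_n(\Q)\bsl\Sigma_n)\ge L_n^{c/2-o(1)}$.
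\end{proof}

\subsection{Bounds for the mass}

\begin{thm}\label{thm:nonconc}
Let $0\ne f\in\F[\bG]\otimes_\Q\overline\Q$, $\delta>0$, and let $\Omega\subset S$ be compact. Then there is $c>0$ such that, for almost all $n$,
\[
\tilde\mu_n\{x\in\Omega\mid|f_n(x_\infty)|<\eps_n^\delta\}\le\eps_n^c .
\]
\end{thm}

\begin{proof}
Replacing $f$ by the product of its Galois conjugates and decreasing $\delta$, we may assume $f\in\F[\bG]$. Call an ideal $(f_1,\dots,f_k)$ of $\F[\bG]$ \emph{heavy} if, for some $\delta$ and $\Omega$, the set of $x\in\Omega$ with $\max_i|f_{i,n}(x_\infty)|<\eps_n^\delta$ has subpolynomial $\tilde\mu_n$-measure. This does not depend on the generators. We have to show that no non-zero ideal is heavy.

The unit ideal is not heavy. If $\mathcal I$ is heavy and $ff'\in\mathcal I$, then $\mathcal I+(f)$ or $\mathcal I+(f')$ is heavy. So maximal heavy ideals are prime. Suppose there is a non-zero heavy ideal, and choose a heavy prime $\mathcal I\ne0$ whose variety has minimal dimension. Then no ideal with a variety of smaller dimension is heavy.

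Let $\mathcal V$ be the space of elements of $\mathcal I$ up to some fixed degree, large enough that $\mathcal V$ generates $\mathcal I$. The group $\bG$ acts on polynomials of bounded degree by left translation. Let $\bH$ and $\bH_n$ be the identity components of the stabilizers of $\mathcal V$ and $\mathcal V_n$. Then $\bH\ne\bG$, since $\mathcal I$ is non-zero and proper. Having no rational characters, $\bH_n$ fixes the primitive integral Pl\"ucker vector $v_n$ of $\mathcal V_n$. The norm of $v_n$ is subpolynomial.

For a rational space $\mathcal W$ of polynomials of the same bounded degree and $x\in S$, let $|x|_{\mathcal W}$ be the norm of evaluation at $x_\infty$ on $\mathcal W\otimes\R$. The Gram determinant of a basis of $\mathcal V$ is a non-zero element of $\F$, so it is subpolynomial. For a suitable $\delta>0$ and a relatively compact open set $\Omega$, the sets $B_n:=\{x\in\Omega\mid|x|_{\mathcal V_n}<\eps_n^\delta\}$ therefore have subpolynomial measure. Let $\Sigma_n$ be as in Proposition \ref{prop:spread}. We shall show that $\tilde\mu_n(\bH_n(\Q)\bsl\Sigma_n)$ is bounded, which is a contradiction.

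Let $\Omega_0\subset S$ be a compact set mapping onto $X$. Suppose that $x\in\Omega_0$, $\gamma\in\bG(\Q)$ and $\gamma x\in\Sigma_n$. Write $\gamma x=hbgk$ with $h\in\bH_n(\A)$, $b\in\overline{B_n}$, $g\in G_p(R)$, $k\in K_f$. Then
\[
\gamma^{-1}v_n=xk^{-1}g^{-1}b^{-1}v_n
\]
is a rational vector of norm $\ll|v_n|$ and denominator $\ll P_n^{O(1)}$. So the spaces $\mathcal W=\gamma^{-1}\mathcal V_n$ that arise in this way form a set $\mathcal E_n$ of subpolynomial cardinality and height. Moreover $\mathcal W\otimes\R=x_\infty b_\infty^{-1}(\mathcal V_n\otimes\R)$, so $|x|_{\mathcal W}\le C\eps_n^\delta$ for a constant $C$. The stabilizer of $\mathcal V_n$ is defined by equations of bounded degree, so it has boundedly many components. Thus $\mathcal W$ determines $\bH_n(\Q)\gamma$ up to boundedly many choices. Put $N_{\mathcal W}:=\{x\in\Omega_0\mid|x|_{\mathcal W}\le C\eps_n^\delta\}$. Using $m\le1+m(m-1)$, we obtain
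\[
\tilde\mu_n(\bH_n(\Q)\bsl\Sigma_n)\ll\sum_{\mathcal W\in\mathcal E_n}\tilde\mu_n(N_{\mathcal W})\le\tilde\mu_n(\Omega_0)+|\mathcal E_n|^2\max_{\mathcal W\ne\mathcal W'}\tilde\mu_n(N_{\mathcal W}\cap N_{\mathcal W'}).
\]
We may assume $|\mathcal E_n|\geq2$, and choose a maximizing pair for each $n$. This defines two distinct spaces over $\F$. Over ${}^*\Q$ they generate two distinct translates of $\mathcal I\otimes_\F{}^*\Q$. That ideal is prime, because $\F$ is algebraically closed in ${}^*\Q$. The two spaces together therefore define a variety of smaller dimension, and the ideal they generate is not heavy. Hence the maximum is at most $\eps_n^c$ for some $c>0$, and the last term tends to $0$.
\end{proof}

\begin{cor}\label{cor:tube}
\begin{enumerate}
\item If $\mu\in\cM$ and $0\ne f\in\overline\Q[\bG]$, then $\tilde\mu\{x\in S\mid f(x_\infty)=0\}=0$.
\item Let $0\ne Y_0\in\fg$ have algebraic coordinates, and let $O\subset G$ be open and relatively compact. Put $O(\eps):=\{g\in O\mid|\Ad(g)Y_0-Y_0|<\eps\}$. Then there is $c>0$ such that $\mu(xO(\eps))\le\eps^c$ for all $\mu\in\cM$, $x\in X$ and $0<\eps<c$.
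\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Theorem \ref{thm:nonconc} with $\mu_n=\mu$ and $f_n=f$.

If (2) fails, there are $\eps_n\to0$, $\mu_n\in\cM$ and bounded $x_n\in S$ such that $B_n:=x_nO(\eps_n)$ has subpolynomial measure. By Proposition \ref{prop:spread} with $\bH=1$, the set $\Sigma_n$ does not inject into $X$ for almost all $n$. So $\gamma_n\Sigma_n$ meets $\Sigma_n$ for some $1\ne\gamma_n\in\bG(\Q)$, whose height is $\ll P_n^{O(1)}$. On $\Sigma_n$ the vector $\Ad(x_\infty)Y_0$ is constant up to $O(\eps_n)$. Hence
\[
g\longmapsto(\Ad(\gamma_n)-1)\Ad(g)Y_0
\]
is $O(\eps_n)$ on $B_n$. By Theorem \ref{thm:nonconc} this polynomial map vanishes identically for almost all $n$. So the centralizer of $\gamma_n$, a rational subalgebra, contains a non-zero ideal of $\fg_\C$. As $\bG$ is $\Q$-simple and adjoint, $\gamma_n=1$, a contradiction.
\end{proof}

\section{Rigidity of invariant limit measures}\label{sec:5}

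The aim of this section is the following theorem.

\begin{thm}\label{thm:rigid}
Let $0\ne Y\in\fg$ be such that $\ad Y$ is diagonalizable over $\R$. Every $\mu\in\cM$ that is invariant under $a:=\exp Y$ is invariant under $G$.
\end{thm}

\subsection{Leafwise measures and relative entropy}
Let $U:=\{u\in G\mid a^{-n}ua^n\to1\text{ as }n\to+\infty\}$. This unipotent group acts freely on $X$. The distance from $xa^n$ to $ya^n$ tends to zero exactly when $y\in xU$.

We use the standard properties of leafwise measures, see \cite[Sections 3 and 4]{Lin} and \cite[Sections 6 and 7]{EL10}. To a finite measure $m$ on $X$, or on a finite $G$-equivariant covering of $X$, one attaches non-zero Radon measures $m_x$ on $U$. They are defined up to scalars for almost all $x$, and describe via $u\mapsto xu$ the conditional measures of $m$ on pieces of $U$-orbits.
\begin{enumerate}
\item[(L1)] If $x$ and $xu$ lie in a suitable conull set, then $m_x\propto u\,m_{xu}$, where $u$ acts by left translation.
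\item[(L2)] If $m$ is $a$-invariant, then $m_{xa}\propto a^{-1}m_xa$ almost everywhere.
\item[(L3)] The $m_x$ do not change if $m$ is lifted to a finite covering, multiplied by a function constant along $U$-orbits, or conditioned on such a function.
\item[(L4)] If almost all $m_x$ are right invariant under a closed subgroup $U'\subset U$, then $m$ is $U'$-invariant.
\end{enumerate}
We also use Hopf's argument: if $m$ is $a$-invariant, an $a$-invariant measurable function is constant along $U$-orbits on a conull set. The next lemma is a form of the product property of leafwise measures in \cite{Lin,EK}.

\begin{lem}\label{lem:product}
Let $\mu$ be an $a$-invariant probability measure on $X$. There is a conull Borel set $X_0$ such that $\mu_x\propto\mu_y$ whenever $x,y\in X_0$ are Hecke equivalent.
\end{lem}

\begin{proof}
It suffices to treat one of the countably many Hecke correspondences. It is given by two finite $G$-equivariant coverings $q_1,q_2:X'\to X$. Let $m_i$ be the lift of $\mu$ under $q_i$, and $m:=m_1+m_2$. The densities $dm_i/dm$ are $a$-invariant, hence constant along $U$-orbits. By (L3), $\mu_{q_iz}\propto m_z$ for $z$ outside an $m_i$-null set $N_i$. Now remove from $X$ the $\mu$-null sets $q_i(N_i)$.
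\end{proof}

The following is a relative version of a theorem of Blanchard, Host and Ruette \cite{BHR}. As in their work, the proof follows the construction of Rokhlin and Sinai.

\begin{lem}\label{lem:entropy}
Let $m$ be an $a$-invariant probability measure on $X$, and $\cA$ a countably generated $\sigma$-algebra, $a$-invariant modulo $m$. Suppose that on a conull set no atom of $\cA$ contains two points of the same $U$-orbit. Then $h_m(a,\cQ_1\mid\cA)=0$ for every finite partition $\cQ_1$.
\end{lem}

\begin{proof}
Write $\cQ^+:=\bigvee_{n\ge1}\cQ a^{-n}$ and $\cQ^N:=\bigvee_{0\le n<N}\cQ a^{-n}$. If $\cQ,\cR$ are finite partitions and $\cQ$ refines $\cQ_1$, then Pinsker's lemma states that
\begin{equation}\label{eq:pinsker}
H(\cQ_1\mid\cQ^+\vee\cR^+a^{-n}\vee\cA)\longrightarrow H(\cQ_1\mid\cQ^+\vee\cA).
\end{equation}
Indeed, for $\cQ_1=\cQ$ the left-hand side is non-decreasing in $n$ and bounded by the right-hand side. Its mean over $0\le n<N$ is
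\[
N^{-1}H\big(\cQ^N\mid(\cQ\vee\cR)^+a^{1-N}\vee\cA\big)\ge h_m(a,\cQ\vee\cR\mid\cA)-N^{-1}H(\cR^N\mid\cQ^N\vee\cA),
\]
and this lower bound tends to $h_m(a,\cQ\mid\cA)$. The general case follows from $H(\cQ\mid\cdot)=H(\cQ_1\mid\cdot)+H(\cQ\mid\cQ_1\vee\cdot)$, since conditioning increases neither term.

Let $\cR_k$ be finite partitions with diameters tending to $0$, and let $\eps>0$. Put $\cQ_{k+1}:=\cQ_k\vee\cR_ka^{-n_k}$. By \eqref{eq:pinsker} we can choose the $n_k$ so that
\[
H(\cQ_1\mid\cQ_k^+\vee\cA)\ge h_m(a,\cQ_1\mid\cA)-\eps\qquad\text{for all }k.
\]
The atoms of $\bigvee_k\cQ_k^+$ lie in $U$-orbits. Together with $\cA$, this $\sigma$-algebra therefore separates the points of a conull set. So the left-hand side tends to $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
The Zariski closure of $a^\Z$ is an $\R$-split torus. After conjugating $Y$ and translating $\mu$, it lies in a maximal $\R$-split torus defined over the real algebraic numbers. Its Lie algebra then contains some $Y_0\ne0$ with algebraic coordinates. The centralizer of $a$ fixes $Y_0$, and every $\Ad(a)$-stable subspace of $\fg$ is $\ad Y_0$-stable.

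All orbits of $\Ad(a)$ on Grassmannians converge to fixed points. Hence Poincar\'e recurrence gives, for any $a$-invariant probability measure:
\begin{enumerate}
\item[(R)] a measurable family of subspaces $\mathfrak s_x\subset\fg$ with $\mathfrak s_{xa}=\Ad(a^{-1})\mathfrak s_x$ is almost everywhere $\Ad(a)$-stable.
\end{enumerate}

\emph{Step 1: the groups $U_x:=\{u\in U\mid u\mu_x\propto\mu_x\}$ are almost all non-trivial.} Let $\cA$ be the $\sigma$-algebra generated by the map sending $x$ to the proportionality class of $\mu_x$. It is $a$-invariant by (L2). By Lemma \ref{lem:product}, each $B\in\cA$ agrees up to a null set with a Hecke-invariant Borel set, namely the saturation of $B\cap X_0$. Lemma \ref{lem:restrict} and Corollary \ref{cor:tube} (2) thus give
\begin{equation}\label{eq:cond}
\mu(B\cap xO(\eps))\le\eps^c\mu(B),\qquad B\in\cA,\quad x\in X,\quad \eps<c,
\end{equation}
where $O$ is a fixed neighbourhood of the identity.

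Suppose that the $a$-invariant set $B_0:=\{x\mid U_x=1\}\in\cA$ has positive measure, and let $m$ be the normalized restriction of $\mu$ to it. By (L1) and Lemma \ref{lem:entropy}, $m$ has zero entropy relative to $\cA$. On the other hand, let $\cQ$ be a finite partition of small diameter. Two points in the same atom of $\cQ_{(n)}:=\bigvee_{|k|\le n}\cQ a^k$ differ by an element $\exp Z$ with $\Ad(a^k)Z$ small for all $|k|\le n$. The components of $Z$ outside $\ker\ad Y$ are then exponentially small. So, for some $c'>0$ and all large $n$, each atom lies in a set $xO(e^{-c'n})$. By \eqref{eq:cond}, $H_m(\cQ_{(n)}\mid\cA)\ge cc'n$, a contradiction.

\emph{Step 2: unipotent invariance.} We argue as in \cite{EK}. By (L2), $U_{xa}=a^{-1}U_xa$. If $U_x$ is discrete and non-trivial, the distance from $1$ to $U_{xa^n}\setminus\{1\}$ tends to $0$. By recurrence this happens only on a null set. So $\mathfrak s_x:=\Lie U_x\ne0$ almost everywhere.

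The identity component $U_x^0$ multiplies $\mu_x$ by a positive character. Its differential is expanded by $a$, so it vanishes by recurrence. By (R) the map $x\mapsto\mathfrak s_x$ is $a$-invariant, hence constant along $U$-orbits. Since $U_{xu}=u^{-1}U_xu$ by (L1), $\mu_x$ is carried by the normalizer of $U_x^0$. Being left invariant under the unimodular group $U_x^0$, it is then also right invariant. Condition $\mu$ on $x\mapsto\mathfrak s_x$. By (L3) and (L4), $\mu$ is an integral of $a$-invariant probability measures $m$, each invariant under a connected group $1\ne U'\subset U$ normalized by $a$.

\emph{Step 3: conclusion.} Let $\mathcal N$ be the image in $X$ of the set of $s\in S$ such that $\Ad(s_\infty)Y_0$ normalizes some rational subalgebra $0\ne\mathfrak m\subsetneq\fg$. For fixed $\mathfrak m$ this is an algebraic condition over $\overline\Q$. It is non-trivial: the normalizer of $\mathfrak m$ is a proper rational subalgebra, and so contains no non-zero ideal of $\fg_\C$. By Corollary \ref{cor:tube} (1), $\mu(\mathcal N)=0$. Hence $m(\mathcal N)=0$ for almost all $m$.

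Fix such an $m$. By Ratner's theorem \cite{Ra}, its $U'$-ergodic component at almost every $x$ is the invariant measure on a closed orbit $xL_x$ of a connected group $L_x\supset U'$. If $s\in S$ represents $x$, then $\Ad(s_\infty)\Lie L_x$ is rational, since closures of unipotent orbits in arithmetic quotients come from $\Q$-subgroups \cite[Proposition 3.2]{Sh}. As $a$ normalizes $U'$, we have $L_{xa}=a^{-1}L_xa$. By (R), $Y_0$ normalizes $\Lie L_x$. For $x\notin\mathcal N$ this forces $L_x=G$, so $m$ is $G$-invariant, and so is $\mu$. \qed

\section{Mass equidistribution for harmonic Hecke eigenforms}\label{sec:6}

\subsection{Harmonic forms and cohomological representations}
Let $K\subset G$ be maximal compact, and $M:=X/K$. Let $V$ be an irreducible finite-dimensional complex representation of $G$, with an admissible inner product. Differential $q$-forms on $M$ with coefficients in the local system of $V$ are elements of $\Hom_K(\wedge^q(\fg/\Lie K),C^\infty(X)\otimes V)$, and $\cH$ acts on them through $C^\infty(X)$. In orthonormal bases, $|\omega|^2$ is the sum of the $|\phi_i|^2$ over the coefficients $\phi_i\in C^\infty(X)$ of $\omega$.

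We say that normalized forms $\omega_j$ \emph{equidistribute} if $\int f|\omega_j|^2\to0$ for every $f\in C(M)$ with mean zero on each component of $M$. If $M$ is connected, this is \eqref{eq:que}. If the $\omega_j$ live on one component, it is \eqref{eq:que} for that component.

Fix a non-compact simple factor $G_1$ of $G$. Let $K_1:=K\cap G_1$, let $\fg_1=\fk\oplus\fp$ be the Cartan decomposition with involution $\theta$, and $V_1$ the tensor factor of $V$ at $G_1$. Let $\ft$ be a Cartan subalgebra of $\fk$, and $\fp^\ft$ its centralizer in $\fp$. Then $\ft\oplus\fp^\ft$ is a Cartan subalgebra of $\fg_1$, and $G_1$ has discrete series exactly when $\fp^\ft=0$. Each $Z\in i\ft$ defines a $\theta$-stable parabolic subalgebra $\fq=\fl\oplus\fu$, where $\ad Z$ vanishes on $\fl$ and is positive on $\fu$. Write $\Delta(\fu\cap\fp)$ for the $\ft$-weights of $\fu\cap\fp_\C$, and $\rho_n$ for their half-sum. Choose positive roots of $\fg_1$ and of $\fk$ compatibly with $\fu$, with half-sums $\rho$ and $\rho_c$. Inner products now come from the Killing form.

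The coefficients of a harmonic form lie in a sum of irreducible unitary representations $\pi$ of $G_1$ with $H^*(\fg_1,K_1;\pi\otimes V_1)\ne0$, see \cite[Chapters I, II and VII]{BW}. By \cite[Sections 5 and 6]{VZ}, each such $\pi$ is of the form $A_\fq(\lambda)$. Here $\lambda$ is the highest weight of $V_1^*$, and it vanishes on $[\fl,\fl]$ and on $\fp^\ft$. With $\Lambda:=\lambda+2\rho_n$, the following holds.
\begin{enumerate}
\item[(V1)] The $K_1$-type of highest weight $\Lambda$ occurs once in $\pi$. Every other $K_1$-type has as highest weight $\Lambda$ plus a non-empty sum of elements of $\Delta(\fu\cap\fp)$.
\item[(V2)] The Casimir element acts on $\pi$ by $\ip{\lambda,\lambda+2\rho}$.
\item[(V3)] The type $\Lambda$ is the only one that $\pi$ shares with $\wedge^*\fp\otimes V_1^*$. Together with the infinitesimal character, it determines $\pi$ among irreducible unitary representations.
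\end{enumerate}
The representation $\pi$ lies in the discrete series exactly when $\fl\cap\fp=0$. A harmonic form is \emph{of type $(\fq,\lambda)$ at $G_1$} if only $A_\fq(\lambda)$ occurs in its coefficients. A smooth unit vector $\phi\in L^2(X)$ is \emph{extremal of type $(\fq,\lambda)$} if it generates $A_\fq(\lambda)$ under $G_1$ and is a highest weight vector of the $K_1$-type $\Lambda$.

\begin{lem}\label{lem:convex}
If $\omega$ is a normalized harmonic Hecke eigenform, then $|\omega|^2$ is a convex combination of functions $\int_{K_1}|\phi(xk)|^2dk$, where the $\phi$ are extremal Hecke eigenfunctions of types occurring in $\omega$.
\end{lem}

\begin{proof}
The operator $\sum_i\ip{\cdot,\phi_i}\phi_i$ is positive, has trace $1$ and finite rank, and commutes with $K_1$. Its kernel on the diagonal is $|\omega|^2$. Decompose its range into irreducible $K_1$-modules on which it is scalar, and take a unit highest weight vector $\phi$ in each. By (V1) and (V3), $\phi$ is extremal. Schur orthogonality gives the claim.
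\end{proof}

\subsection{Asymptotic invariance}

\begin{proposition}\label{prop:inv}
Let $\fq\subset\fq'=\fl'\oplus\fu'$ be $\theta$-stable parabolic subalgebras and $Y\in\fl\cap\fp$. Assume that $\fq'=\fq$ or that $Y$ is central in $\fl'$. Let $\phi$ be extremal of type $(\fq,\lambda)$, and suppose that $\ip{\lambda,\gamma}\ge m$ for all $\gamma\in\Delta(\fu'\cap\fp)$, where $m$ is large in terms of $G_1$. Then
\[
\int_X(Yf)\,|\phi|^2\ll_{f,Y}m^{-1/2},\qquad f\in C^\infty(X).
\]
\end{proposition}

\begin{proof}
We first show that $\|Y\phi\|\ll1$, uniformly in $\lambda$. Let $\{Y_i\}$ be an orthonormal basis of $\fp$. Since $\lambda$ is orthogonal to the roots of $\fl$ and vanishes on $\fp^\ft$, we have $\ip{\lambda,\rho}=\ip{\lambda,\rho_c+\rho_n}$. By (V2),
\[
\sum_i\|Y_i\phi\|^2=\ip{\Lambda,\Lambda+2\rho_c}-\ip{\lambda,\lambda+2\rho}=2\ip{\Lambda,\rho_n}+O(1).
\]
Now use instead an orthonormal basis of $\fp_\C$ made up of a basis of $\fl\cap\fp$, weight vectors $X_\gamma\in\fu\cap\fp_\C$, and their conjugates. We have
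\[
\|X_\gamma\phi\|^2-\|\overline{X}_\gamma\phi\|^2=\ip{[X_\gamma,\overline X_\gamma]\phi,\phi}=\ip{\Lambda,\gamma}.
\]
So the $X_\gamma$ alone contribute at least $2\ip{\Lambda,\rho_n}$, and $\fl\cap\fp$ contributes $O(1)$.

Next we locate $Y\phi$. It lies in $K_1$-types $\Lambda+\gamma$, with $\gamma$ a weight of $\fp_\C$. By (V1), $\gamma=0$ or $\gamma\in\Delta(\fu\cap\fp)$. Let $Z$ and $Z'$ define $\fq$ and $\fq'$; both commute with $Y$. The component with $\gamma=0$ lies in the top $Z$-eigenspace of the type $\Lambda$. This eigenspace is $\C\phi$, because $\Lambda$ is a character of $\fl\cap\fk_\C$.

Suppose that $\gamma\ne0$ and $\gamma(Z')=0$, so that $\fq'\ne\fq$ and $Y$ is central in $\fl'$. The corresponding component lies in the top $Z'$-eigenspace of its type, so it is killed by $\fu'\cap\fk_\C$. It is also killed by the positive root vectors of $\fl'\cap\fk_\C$, which commute with $Y$. It is thus a highest weight vector of weight $\Lambda\ne\Lambda+\gamma$, and must vanish. Consequently
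\[
Y\phi=c\phi+v,\qquad c=\ip{Y\phi,\phi}\in i\R,\qquad\|v\|\ll1,
\]
where $v$ lies in the types $\Lambda+\gamma$ with $\gamma\in\Delta(\fu'\cap\fp)$. Its weights are of the form $\Lambda+\gamma'$, with $\gamma'$ a weight of $\fl$.

Let $E_\beta$ be normalized positive root vectors of $\fk_\C$, and $D:=2\sum_\beta E_\beta^*E_\beta$. The formula for the Casimir element of $K_1$ shows that $D$ acts on the weight $\Lambda+\gamma'$ in the type $\Lambda+\gamma$ by
\[
|\Lambda+\gamma+\rho_c|^2-|\Lambda+\gamma'+\rho_c|^2=2\ip{\lambda,\gamma}+O(1)\ge m .
\]
Hence $v=Dv'$ with $2\sum_\beta\|E_\beta v'\|^2=\ip{v,v'}\ll m^{-1}$. We may take $f$ real. Since $c$ is imaginary and $E_\beta\phi=0$, integration by parts gives
\[
\int_X(Yf)|\phi|^2=-2\operatorname{Re}\ip{v,f\phi}=-4\operatorname{Re}\sum_\beta\ip{E_\beta v',(E_\beta f)\phi}\ll m^{-1/2}.\qedhere
\]
\end{proof}

\subsection{The main results}

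\begin{thm}\label{thm:main1}
Let $\bG$ and $M$ be as above, $G_1$ a simple factor of $G$, and $\fq$ a $\theta$-stable parabolic subalgebra for $G_1$ with $\fl\cap\fp\ne0$. Let $\omega_j$ be normalized harmonic Hecke eigenforms on $M$ of type $(\fq,\lambda_j)$ at $G_1$, where $\ip{\lambda_j,\gamma}\to\infty$ for all $\gamma\in\Delta(\fu\cap\fp)$. Then the $\omega_j$ equidistribute.
\end{thm}

\begin{proof}
Suppose not. By Lemma \ref{lem:convex}, there are a function $f\in C(M)$ with mean zero on each component and, along a subsequence, extremal Hecke eigenfunctions $\phi_j$ of type $(\fq,\lambda_j)$ such that $|\phi_j|^2dx$ converges to some $\mu\in\cM$ with $\mu(f)\ne0$. Choose $0\ne Y\in\fl\cap\fp$. By Proposition \ref{prop:inv} with $\fq'=\fq$, the measure $\mu$ is invariant under $\exp Y$. By Theorem \ref{thm:rigid} it is $G$-invariant, so that $\mu(f)=0$.
\end{proof}

\begin{thm}\label{thm:main2}
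Let $\omega_j$ be normalized harmonic Hecke eigenforms on $M$, of arbitrary degrees, with coefficients in $V_j$. Let $\lambda_j$ be the highest weight of $V_j$ at a simple factor $G_1$. Assume that
\begin{enumerate}
\item $G_1$ has no discrete series and $\min_{\alpha>0}\ip{\lambda_j,\alpha}\to\infty$, or
\item $G_1$ is a complex group or $\mathrm{SL}(n,\R)$ with $n$ odd, and $|\lambda_j|\to\infty$.
\end{enumerate}
Then the $\omega_j$ equidistribute.
\end{thm}

\begin{proof}
Both hypotheses are unchanged on passing to $V_j^*$, so let $\lambda_j$ denote the highest weight of the dual. If the assertion fails, we obtain extremal Hecke eigenfunctions $\phi_j$ and a limit $\mu\in\cM$ that is not $G$-invariant, as in the previous proof. Along a subsequence the $\phi_j$ have types $(\fq,\lambda_j)$ with the same $\fq$ and the same positive roots. It suffices to show that $\mu$ is invariant under $\exp Y$ for some $0\ne Y\in\fp$.

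In case (1), take $0\ne Y\in\fp^\ft\subset\fl$. The elements of $\Delta(\fu\cap\fp)$ are restrictions of positive roots, so Proposition \ref{prop:inv} applies with $\fq'=\fq$.

In case (2), we may assume that for each positive root $\alpha$ the sequence $\ip{\lambda_j,\alpha}$ is bounded or tends to infinity. The roots of the second kind span the nilradical $\fu'$ of a proper parabolic subalgebra $\fq'\supset\fq$. It is $\theta$-stable, because the $\lambda_j$ vanish on $\fp^\ft$. So $\fl'$ is the centralizer of some $0\ne Z_0\in\ft$. If $G_1$ is complex, let $Y\in\fp$ be the image of $Z_0$ under the complex structure. If $G_1=\mathrm{SL}(n,\R)$ with $n$ odd, the skew-symmetric matrix $Z_0$ has a non-zero proper kernel. Let $Y$ then be the traceless part of the orthogonal projection onto this kernel. In both cases $Y\ne0$ is central in $\fl'$, so it lies in $\fp^\ft\subset\fl$, and Proposition \ref{prop:inv} applies.
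\end{proof}

\begin{ex}[\textbf{Hyperbolic manifolds}]
Let $G_1=\mathrm{SO}(n,1)^0$, let the other factors of $G$ be compact, and let $0<q<n/2$. Harmonic $q$-forms have a type for which $\fl$ contains $\mathfrak{so}(n-2q,1)$ and $\Delta(\fu\cap\fp)=\{e_1,\dots,e_q\}$ in the usual coordinates. By Theorem \ref{thm:main1}, Hecke eigenforms of degree $q$ equidistribute once the $q$-th entry of the highest weight tends to infinity. The Hodge star gives the same in degree $n-q$. For $q=1$ the coefficients are harmonic polynomials of growing degree, and such forms arise from totally geodesic hypersurfaces \cite{Mil}.
\end{ex}

\begin{ex}[\textbf{Division algebras}]
Let $D$ be a central division algebra of degree $n\ge2$ over a number field $F$, and $\bG:=\mathrm{Res}_{F/\Q}\mathrm{PGL}(1,D)$. By Theorem \ref{thm:main2}, harmonic Hecke eigenforms equidistribute whenever their weight at one complex place of $F$ tends to infinity. The same holds at a real place if $n$ is odd. If $n\ge4$ is even, it holds at a real place under condition \eqref{eq:walls}.
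\end{ex}

\end{document}
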